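# Generic vector fields have no $C^1$ first integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Thom's conjecture on first integrals for integrals of class $C^1$, in every dimension and every $C^r$ topology, $1\le r\le\infty$. In the $C^1$ topology we also exclude all integrals in the Sobolev space $W^{1,d}$, where $d$ is the dimension, and we show that this exponent is sharp. As a consequence, a $C^1$-generic vector field has trivial centralizer.

## 1. Introduction

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$, and put $n=d-1$. Let $\mathfrak X^r$ be the space of $C^r$ vector fields with the $C^r$ topology. "Generic" means "in a residual set". We write $X_t$ for the flow of $X$, $\operatorname{Sing}X$ for its set of zeros, and $\Omega(X)$ for its nonwandering set. A *first integral* is a function that is constant along orbits.

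Thom conjectured that a generic vector field has no nontrivial first integral. See [CDS] for the history.

### Previous results

* Peixoto [P] excluded integrals of class $C^d$ for $C^1$-generic fields. Bewley (1971) extended this to all $r$, and Mañé (1973) simplified the proof; see [CDS]. Hurley [H] proved the corresponding statement for diffeomorphisms. These proofs need a regular value of the integral, which they obtain from Sard's theorem.
* Cresson, Daniilidis and Shiota [CDS] treated, for $r=1$, Lipschitz integrals that are definable in an o-minimal structure after a fixed change of coordinates. They too use a Sard theorem.
* Leguil, Obata and Santiago [LOS] studied Smale's centralizer problem for vector fields, whose $C^1$ version for diffeomorphisms was solved in [BCW]. They showed that, for $C^1$-generic $X$, every commuting field is $fX$ for a first integral $f$. They proved that $f$ is constant under additional hypotheses, such as a countable spectral decomposition, and identified Thom's conjecture as the missing step in general.

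By Whitney's classical example, a nonconstant $C^1$ function may have no regular value in its range. The case of $C^1$ integrals is stated as open, even for $r=1$, in [LOS] and [O, Conjecture 1].

### New results

Let $\mathcal I(X)$ be the set of first integrals that are continuous on $M$ and $C^1$ on $M\setminus\operatorname{Sing}X$.

**Theorem A.** *Let $1\le r\le\infty$. For generic $X\in\mathfrak X^r$, every element of $\mathcal I(X)$ is constant. In particular, $X$ has no nonconstant $C^1$ first integral.*

Call $\varphi\in W^{1,p}(M)$ a first integral if $d\varphi(X)=0$ almost everywhere.

**Theorem B.** *For generic $X\in\mathfrak X^1$, every first integral in $W^{1,d}(M)$ is constant. In particular, every Lipschitz first integral is constant. For each $1\le p<d$, there is a nonempty open set of fields in $\mathfrak X^1$ having nonconstant first integrals in $W^{1,p}(M)$.*

**Corollary C.** *For generic $X\in\mathfrak X^1$, every $C^1$ vector field $Y$ with $[X,Y]=0$ is a constant multiple of $X$.*

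**Theorem D.** *Let $1\le r\le\infty$. For generic $f\in\operatorname{Diff}^r(M)$, a continuous $f$-invariant function is locally constant on every open set on which it is $C^1$.*

We do not settle the conjecture for integrals that are merely continuous.

### Method

The starting point is the linking argument of Fisher [F, §3]. A $C^r$-small perturbation in a wandering neighbourhood leaves the past and the future of that neighbourhood unchanged, and alters only how they are glued. Fisher uses finitely many such perturbations to create robust links between basins of hyperbolic repellers and attractors. He then propagates the identity $g=\mathrm{id}$, for a commuting map $g$, across these links.

Without hyperbolicity there may be no basins to link. We show that the future of any wandering tube nevertheless forces all integrals to be constant along a family of curves, and that the past does the same. We link these two families by perturbations of Fisher's type. The induction is on a rank, as in the orbit theorem of control theory [S]. On the interior of $\Omega(X)$, a Baire category argument replaces the closing lemma.

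For Theorem B we use rapidly oscillating perturbations in disjoint tubes. Testing an integral against a resonant mode goes back to Poincaré. Towers for a non-invariant measure were used to build $C^1$ perturbations in [AB].

We use the Kupka–Smale theorem in the following form: a generic field has finitely many zeros and countably many periodic orbits.

## 2. The residual set for Theorem A

**Lemma 1.** *Let $\mathcal A\subset\mathfrak X^r$ have the Baire property, and let $F\subset\mathfrak X^r$ be a closed linear subspace. For generic $X$ the following holds: if $X\in\mathcal A$, then $X+Y\in\mathcal A$ for a residual set of $Y$ in some neighbourhood of $0$ in $F$.*

*Proof.* Choose an open set $\mathcal O$ such that $\mathcal Z=\mathcal A\,\triangle\,\mathcal O$ is meagre. The map $(X,Y)\mapsto(X+Y,Y)$ is a homeomorphism of $\mathfrak X^r\times F$, so $\{(X,Y):X+Y\in\mathcal Z\}$ is meagre. By the Kuratowski–Ulam theorem [K, 8.41], for generic $X$ the set $\{Y\in F:X+Y\in\mathcal Z\}$ is meagre in $F$. We may also require $X\notin\mathcal Z$. If such an $X$ lies in $\mathcal A$, then it lies in $\mathcal O$, and the conclusion follows. ∎

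Fix the following data:

* a countable basis $\mathcal B$ of open coordinate balls;
* smooth functions $\rho_B\ge0$ with $\{\rho_B>0\}=B$, for $B\in\mathcal B$;
* a finite family $\mathcal V=-\mathcal V$ of smooth fields spanning every tangent space.

Let $F_B\subset\mathfrak X^r$ be the closed subspace of fields vanishing outside $B$. Define
$$\mathcal P_B=\{X: B\subset\Omega(X)\},$$
$$\mathcal Q_B=\{X: X\text{ has no zero in }\overline B,\text{ and some }\varphi\in\mathcal I(X)\text{ has no critical point in }B\}.$$

The set $\mathcal P_B$ is a $G_\delta$. Indeed, it is defined by the open conditions "$X_t(B')\cap B'\neq\emptyset$ for some $t>T$", where $T\in\mathbb N$ and $B'\in\mathcal B$ is contained in $B$.

The set $\mathcal Q_B$ is the projection of a Borel set of pairs $(X,\varphi)\in\mathfrak X^r\times C^0(M)$. To see this, note first that invariance is a closed condition. The conditions "$\varphi$ is $C^1$ on $B'$" and "$\varphi$ is $C^1$ without critical points on $B'$" are Borel, by the Lusin–Souslin theorem [K, 15.1] applied to the inclusion $C^1(B')\to C^0(B')$. Finally, $\varphi$ is $C^1$ off $\operatorname{Sing}X$ exactly when, for every $B'\in\mathcal B$, either $X$ has a zero in $\overline{B'}$ or $\varphi$ is $C^1$ on $B'$. Thus $\mathcal Q_B$ is analytic, and so it has the Baire property [K, 21.6].

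Let $\mathcal R$ be the residual set of fields that have finitely many zeros and satisfy Lemma 1 for the countably many pairs
$$(\mathcal P_B,\ \mathbb R\rho_BV),\qquad(\mathcal Q_B,\ F_{B'}),\qquad B,B'\in\mathcal B,\ V\in\mathcal V .$$

## 3. Proof of Theorem A

Suppose that $X\in\mathcal R$ and that $\varphi\in\mathcal I(X)$ is not constant. Since $M\setminus\operatorname{Sing}X$ is connected and dense, the open set
$$W=\{x\notin\operatorname{Sing}X: d\varphi(x)\ne0\}$$
is nonempty.

### Step 1. The set $W$ contains a wandering point

Suppose that $W\subset\Omega(X)$. Choose $B\in\mathcal B$ and $V\in\mathcal V$ with $\overline B\subset W$ and $d\varphi(V)>0$ on $B$. Then $X\in\mathcal P_B$. By the definition of $\mathcal R$, there is $s>0$ such that $Z=X+s\rho_BV$ belongs to $\mathcal P_B$.

Every zero of $X$ is a zero of $Z$, so $Z$-orbits starting in $B$ avoid $\operatorname{Sing}X$. Along these orbits
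$$d\varphi(Z)=s\rho_B\,d\varphi(V)\ge0,$$
with strict inequality in $B$. Hence each $x\in B$ has a neighbourhood $U\subset B$ with $\inf_U\varphi\circ Z_1>\sup_U\varphi$. It follows that $Z_t(U)\cap U=\emptyset$ for all $t\ge1$. This contradicts $Z\in\mathcal P_B$.

### Step 2. Past, future and gluing

Take a wandering point in $W$ and a ball $B\in\mathcal B$ containing it, with $\overline B\subset W$. Then $X\in\mathcal Q_B$. Choose a smooth open $n$-disc $\Sigma\subset B$ through this point, transverse to $X$, and so small that
$$\iota:\mathbb R\times\Sigma\to M,\qquad\iota(t,z)=X_t(z)$$
is injective. Thus $(t,z)$ are $C^1$ coordinates on an open tube. Choose $B'\in\mathcal B$ with $\overline{B'}\subset\iota((0,1)\times\Sigma)$, and let $\Sigma'\subset\Sigma$ be the projection of $B'$.

For $Y$ in a small open neighbourhood $\mathcal U$ of $0$ in $F_{B'}$, the $t$-component of $X+Y$ exceeds $1/2$. Then $X+Y$ has the same zeros as $X$. Its orbit through $z\in\Sigma$ crosses $\iota([0,1]\times\Sigma)$ and exits at a point $X_1(h_Y(z))$. The map $h_Y$ is a $C^1$ diffeomorphism of $\Sigma$. It depends continuously on $Y$ in the $C^1$ topology, and $h_0=\mathrm{id}$. After shrinking $\mathcal U$, the definition of $\mathcal R$ gives
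$$X+Y\in\mathcal Q_B\quad\text{for a residual set of }Y\in\mathcal U.\tag{1}$$

Let $\mathcal A^+$ consist of the functions $v\in C^1(\Sigma)$ for which there is $\Phi\in C^0(M)$, of class $C^1$ off $\operatorname{Sing}X$, with
$$\Phi(X_t(z))=v(z)\qquad\text{for all }z\in\Sigma,\ t\ge1 .$$
Define $\mathcal A^-$ in the same way, using $t\le0$. These two families do not depend on $Y$.

The perturbation $Y$ vanishes on the half-tubes $t\le0$ and $t\ge1$. So, for every $\psi\in\mathcal I(X+Y)$,
$$u:=\psi|_\Sigma\in\mathcal A^-,\qquad v:=\psi\circ X_1|_\Sigma\in\mathcal A^+,\qquad u=v\circ h_Y.\tag{2}$$

**Lemma 2.** *At every point of $\Sigma$, the differentials of the functions in $\mathcal A^+$ span a space of dimension at most $n-1$. The same holds for $\mathcal A^-$.*

*Proof.* Suppose that $v_1,\dots,v_n\in\mathcal A^+$ have independent differentials at some point. Then the image of $\mathbf v=(v_1,\dots,v_n)$ has nonempty interior. Let $\Phi:M\to\mathbb R^n$ be formed from the corresponding extensions.

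Choose countably many smooth open $n$-discs $S_i$, transverse to $X$, whose union meets every nonsingular orbit. Each $\Phi|_{S_i}$ is a $C^1$ map between manifolds of *equal* dimension, so its critical values have measure zero. Hence there is $z\in\Sigma$ such that $c=\mathbf v(z)$ is a regular value of every $\Phi|_{S_i}$ and is not in the finite set $\Phi(\operatorname{Sing}X)$.

The set $\omega(z)$ is nonempty, invariant, and contained in $\Phi^{-1}(c)$. It contains no zero, so it contains a point $x$ of some $S_i$. The orbit of $z$ is not periodic, so it meets $S_i$ in infinitely many distinct points converging to $x$. All of them lie in $\Phi^{-1}(c)$. This contradicts the local injectivity of $\Phi|_{S_i}$ at $x$.

For $\mathcal A^-$, use the $\alpha$-limit set. ∎

Choose a point of $\Sigma'$ at which the dimension $j\le n-1$ of the span for $\mathcal A^+$ is maximal over $\Sigma'$. Take $v_1,\dots,v_j\in\mathcal A^+$ with independent differentials there, and complete them to a $C^1$ chart on a neighbourhood in $\Sigma'$. By maximality, on this neighbourhood every $v\in\mathcal A^+$ has $dv\in\operatorname{span}(dv_1,\dots,dv_j)$. In particular, its derivative along the last coordinate vanishes. Repeat the construction for $\mathcal A^-$ inside this neighbourhood.

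We obtain a nonempty open set $O\subset\Sigma'$ carrying two $C^1$ charts. Let $\alpha_s$ and $\beta_s$ be translation by $s$ along the last coordinate of the chart for $\mathcal A^-$ and for $\mathcal A^+$, respectively. Each is defined as long as the coordinate segment stays in $O$. These local flows are jointly $C^1$ and have nowhere vanishing velocity. They satisfy
$$u\circ\alpha_s=u\quad(u\in\mathcal A^-),\qquad v\circ\beta_s=v\quad(v\in\mathcal A^+).\tag{3}$$

### Step 3. Changing the gluing

**Lemma 3.** *Let $Y\in\mathcal U$ and $z\in O$. Let $E\subset\Sigma\setminus\{z\}$ be finite, let $P\subsetneq T_z\Sigma$ be a subspace, and let $0\ne w\in T_{h_Y(z)}\Sigma$. Then there is $Y'\in\mathcal U$ such that $h_{Y'}=h_Y$ near $E$, and*
$$h_{Y'}(z)=h_Y(z),\qquad Dh_{Y'}(z)^{-1}w\notin P .$$

*Proof.* Put $Z=X+Y$. Let $c(t)=Z_t(z)$, $0\le t\le\tau$, be the orbit arc from $\Sigma$ to $X_1(\Sigma)$. This arc meets $B'$. Otherwise it would be the $X$-orbit arc of $z$, which does meet $B'$ because $z\in\Sigma'$. Fix $x=c(t_0)\in B'$.

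Choose a nonzero covector $\zeta\in T_z^*M$ annihilating $P$ and $Z(z)$. Put
$$\tilde w=DX_1w,\qquad w_t=DZ_{t-\tau}\tilde w,\qquad\zeta_t=\zeta\circ DZ_{-t}(c(t)).$$
The vector $w_t$ is not tangent to $c$. Since $c$ is an embedded $C^r$ arc, there is a $C^r$ function $g$ near $x$ that vanishes on $c$ and has $dg(w_{t_0})=1$. Choose a smooth field $V$ with $\zeta_{t_0}(V(x))=1$.

Let $\rho\ge0$ be a smooth bump function with $\rho(x)>0$, supported in $B'$ and in the domain of $g$. Take its support so small that:

* it misses the $Z$-orbit arcs from $E$ to $X_1(\Sigma)$;
* $\zeta_t(V)\,dg(w_t)>0$ whenever $c(t)\in\operatorname{supp}\rho$.

Put $Y'=Y+\epsilon\rho gV$, which belongs to $\mathcal U$ for small $\epsilon$. The arc $c$ and the arcs starting near $E$ are unchanged. This gives the first two conclusions.

Since $\zeta$ annihilates the flow direction,
$$a(\epsilon):=\zeta\big(Dh_{Y'}(z)^{-1}w\big)=\zeta\big(D(X+Y')_{-\tau}\tilde w\big).$$
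Along $c$, the derivative of $\rho gV$ is $\rho\,V\otimes dg$. The variational equation therefore gives
$$a'(0)=-\int_0^\tau\rho(c(t))\,\zeta_t(V)\,dg(w_t)\,dt<0 .$$
So $a(\epsilon)\ne0$ for all small $\epsilon\ne0$, which gives the last conclusion. ∎

### Step 4. Linking

Fix $z_0\in O$, and shrink $\mathcal U$ so that $h_Y(z_0)\in O$ for all $Y\in\mathcal U$. Statement (1) and Lemma 3 remain valid. For $m\ge1$ and $\sigma=(t_1,s_1,\dots,t_m,s_m)$, define
$$z_{2i-1}=h_Y^{-1}\beta_{t_i}h_Y(z_{2i-2}),\qquad z_{2i}=\alpha_{s_i}(z_{2i-1}),\qquad G_Y(\sigma)=z_{2m}.$$
Call $(Y,\sigma)$ *admissible* if all these points are defined and lie in $O\cap h_Y^{-1}(O)$. For each $m$, the admissible pairs form a nonempty open set. On it, $G_Y$ is $C^1$ in $\sigma$, and $DG_Y(\sigma)$ is continuous in $(Y,\sigma)$. By (2) and (3),
$$\text{every }\psi\in\mathcal I(X+Y)\text{ is constant on the image of }G_Y.\tag{4}$$

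Let $k$ be the largest rank of $DG_Y(\sigma)$, over all $m$ and all admissible pairs. We claim that $k=n$.

Suppose that $k<n$, and take a pair attaining $k$. A small change of $s_m$ keeps the rank equal to $k$, by lower semicontinuity and maximality. It moves $z:=z_{2m}$ along an arc and fixes the earlier points. We may therefore assume that
$$z\notin E:=\{z_0,\dots,z_{2m-1}\}.$$
Apply Lemma 3 with $P=\operatorname{im}DG_Y(\sigma)$ and $w=\partial_t\beta_t(h_Y(z))|_{t=0}$. The pair $(Y',\sigma)$ is admissible, and $G_{Y'}=G_Y$ near $\sigma$. The pair $(Y',(\sigma,0,0))$ is also admissible. The image of its derivative contains both $P$ and $Dh_{Y'}(z)^{-1}w\notin P$. This contradicts the maximality of $k$ and proves the claim.

Having rank $n$ is an open condition. So the image of $G_Y$ has interior in $\Sigma$ for all $Y$ in a nonempty open subset of $\mathcal U$. By (1), one such $Y$ satisfies $X+Y\in\mathcal Q_B$. Let $\psi\in\mathcal I(X+Y)$ have no critical point in $B$. Since $\Sigma\subset B$ is transverse to the flow, $\psi|_\Sigma$ has no critical point. By (4), however, it is constant on a nonempty open subset of $\Sigma$. This contradiction proves Theorem A. ∎

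## 4. Proofs of Corollary C and Theorem D

*Proof of Corollary C.* Theorem B of [LOS] states that, for generic $X\in\mathfrak X^1$, every $C^1$ field $Y$ commuting with $X$ has the form $fX$ with $f$ continuous on $M$. Off $\operatorname{Sing}X$, the function $f=\langle X,Y\rangle/|X|^2$ is $C^1$, and $0=[X,fX]=df(X)\,X$. Thus $f\in\mathcal I(X)$, and Theorem A shows that $f$ is constant. ∎

*Proof of Theorem D.* We follow Sections 2 and 3, with these changes.

Lemma 1 holds with $X+Y$ replaced by $f\circ h$, where $h$ ranges over a Polish group mapped continuously and homomorphically into $\operatorname{Diff}^r(M)$. The proof is the same, because $(f,h)\mapsto(f\circ h,h)$ is a homeomorphism. Define $\mathcal P_B$ as before. Let $\mathcal Q_B$ consist of the maps having a continuous invariant function that is $C^1$ without critical points on $B$. Apply the lemma to $\mathcal P_B$ with the flow $(h_s)$ of $\rho_BV$, and to $\mathcal Q_B$ with the group of $C^r$ diffeomorphisms equal to the identity outside $B'$.

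Suppose that a generic $f$ has a continuous invariant function $\varphi$ that is $C^1$ without critical points on a nonempty open set $W$. In Step 1 we have $\varphi\circ f\circ h_s\ge\varphi$ for $s>0$, with strict inequality on $B$. As before, $W$ must contain a wandering point.

In Step 2, take $\Sigma=B$ with $\overline B\subset W$ and with pairwise disjoint iterates. Take $\Sigma'=B'$ with $\overline{B'}\subset B$, and replace $n$ by $d$. The gluing map of $f\circ h$ is $h$ itself. Let $\mathcal A^+$ consist of the $v\in C^1(B)$ for which some $\Phi\in C^0(M)$ satisfies $\Phi\circ f^j=v$ on $B$ for all $j\ge1$. Define $\mathcal A^-$ using $j\le0$. If $\psi$ is continuous, invariant under $f\circ h$, and $C^1$ on $B$, then (2) holds with $u=\psi|_B$ and $v=\psi\circ f|_B$.

For Lemma 2, suppose that $(v_1,\dots,v_d)$ is injective on a closed ball $D\subset B$ centred at $z$. Uniform continuity of the extensions gives $\operatorname{dist}(f^j(z),f^j(\partial D))\ge c>0$ for all $j\ge1$. Each $f^j(D)$ then contains a ball of radius $c$. This is impossible, because these sets are disjoint. The argument for $\mathcal A^-$ is the same.

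For Lemma 3, compose $h$ with a diffeomorphism close to the identity that is supported near $z$, fixes $z$, and has a suitable derivative there. Step 4 is unchanged. ∎

## 5. Proof of Theorem B

Write $\|Y\|_{C^1}=\sup|Y|+\sup|\nabla Y|$. Let $q=d/n$ be the exponent conjugate to $d$. Lebesgue measure in $\mathbb R^n$ is denoted by $|\cdot|$.

### 5.1 A generic integral would persist

**Lemma 4.** *For generic $X\in\mathfrak X^1$, if $X$ has a nonconstant integral in $W^{1,d}$, then it has a nonconstant integral $\varphi\in W^{1,d}$ with the following property. For every $\eta>0$ there is $\varepsilon>0$ such that*
$$\|X'-X\|_{C^1}<\varepsilon\ \Longrightarrow\ X'\text{ has an integral }\psi\in W^{1,d}\text{ with }\|d\psi-d\varphi\|_{L^d}\le\eta.\tag{5}$$

*Proof.* The space $H$ of mean-zero $W^{1,d}$ functions, with norm $\|d\psi\|_{L^d}$, is uniformly convex. For $g$ in a countable dense subset of $C^0(M)$, put
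$$E_g(X)=\inf\Big\{\|d\psi\|_{L^d}:\psi\in H,\ d\psi(X)=0,\ \int g\psi=1\Big\}\in[0,\infty].$$
When finite, this infimum is attained at a unique function.

Suppose that $X_j\to X$ and that $\psi_j$ is a bounded sequence satisfying the constraints for $X_j$. Every weak limit point then satisfies the constraints for $X$. So $E_g$ is lower semicontinuous, and a generic $X$ is a continuity point of every $E_g$.

If such an $X$ has a nonconstant integral, some $E_g(X)$ is finite. Let $\varphi$ be its minimizer. If $X_j\to X$, the minimizers for $X_j$ exist for large $j$, and their norms tend to that of $\varphi$. By uniqueness they converge weakly to $\varphi$. By uniform convexity they converge strongly. ∎

From now on, suppose that $X$ is Kupka–Smale and that $\varphi$ is as in Lemma 4. We shall reach a contradiction.

Choose a smooth transversal open disc $\Sigma$, identified with a ball in $\mathbb R^n$, and $\delta>0$, such that $\iota(t,y)=X_t(y)$ is injective on $[0,\delta]\times\Sigma$ and $d\varphi$ is not almost everywhere zero on the image of this box. The map $\iota:\mathbb R\times\Sigma\to M$ is a $C^1$ local diffeomorphism.

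Give $\mathbb R\times\Sigma$ the pulled-back metric, which is continuous, and write its volume as $J(t,y)\,dt\,dy$. All norms of vectors and covectors below refer to this metric. We regard $k\in(\mathbb R^n)^*$ as the form $k\cdot dy$, so its norm $|k|$ depends on $(t,y)$.

We have $\varphi\circ\iota(t,y)=u(y)$ almost everywhere, with $u\in W^{1,d}_{\rm loc}(\Sigma)$. Put $\xi=du$. By Lusin's theorem there is a compact set $K\subset\Sigma$ of positive measure, containing no periodic point, on which $\xi$ is continuous and nonzero.

### 5.2 Oscillating perturbations

An *$\varepsilon$-probe* at $y\in K$ on a compact interval $I$ is a triple $(k,\theta,V)$, where
$$0\ne k\in(\mathbb R^n)^*,\qquad0\le\theta\in C_c^\infty(\operatorname{int}I),\qquad V\in C_c(\operatorname{int}I;\mathbb R\times\mathbb R^n),$$
and $|V|\,|k|<\varepsilon$ along $I\times\{y\}$. Its *gain* and *cost* are the following integrals along $I\times\{y\}$:
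$$\text{gain}=\int\theta\,\xi(y)(V)\,dt,\qquad\text{cost}=\int\Big(\theta|V|+\frac{|\theta'|}{|k|}\Big)^qJ^{1-q}\,dt.$$

**Lemma 5.** *Let $\varepsilon,\eta$ satisfy (5). Let $F_1,\dots,F_L\subset K$ be disjoint compact sets, and let $I_1,\dots,I_L$ be compact intervals such that $\iota$ is injective on $\bigcup I_l\times F_l$. Let $m>0$ be integrable on $F=\bigcup F_l$. Suppose that each $y\in F_l$ has an $\varepsilon$-probe on $I_l$ with gain $>m(y)/2$ and cost $<Cm(y)$. Then*
$$\int_Fm\le4\,(4\eta)^d\,C^n.$$

*Proof.* We first thicken the probes. Since $\iota$ is a local diffeomorphism, there are disjoint open sets $O_l\supset F_l$ such that $\iota$ is injective on $\bigcup I_l\times O_l$.

Let $y\in F_l$ be a Lebesgue point of $\xi$ and of $m1_F$, and let $D\subset O_l$ be a sufficiently small ball centred at $y$. Then $\int_{D\cap F}m\le2m(y)|D|$. Multiply the functions $\theta$ and $V$ of the probe by a cutoff in $C_c^\infty(D;[0,1])$ that equals $1$ on most of $D$. On $I_l\times D$ we still have $\sup|V||k|<\varepsilon$. The gain integrated over $D$ exceeds $m(y)|D|/2$, and the integrated cost is less than $Cm(y)|D|$.

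By Vitali's covering theorem, there are finitely many disjoint such balls $D_i$, with centres $y_i$, for which
$$S:=\sum_im(y_i)|D_i|\ge\tfrac14\int_Fm .$$
The corresponding open boxes embed disjointly in $M$. On their union $Q$ we obtain compactly supported $\theta$ and $V$, and a locally constant $k$, with $\sup|V||k|<\varepsilon$ and
$$\int_Q\theta\,d\varphi(V)\ge\frac S2,\qquad\int_Q\Big(\theta|V|+\frac{|\partial_t\theta|}{|k|}\Big)^qJ^{1-q}\le CS.\tag{6}$$
Here and below, integrals and divergences on $Q$ are taken with respect to $dt\,dy$. We claim that
$$\frac12\int_Q\theta\,d\varphi(V)\le\eta\Big(\int_Q\Big(\theta|V|+\frac{|\partial_t\theta|}{|k|}\Big)^qJ^{1-q}\Big)^{1/q}.\tag{7}$$

Put $s=k\cdot y$, a $C^1$ function on $Q$ with $\partial_ts=0$. By uniform approximation, we may assume that $V$ is a smooth vector field on $M$ supported in $Q$. It also suffices to prove (7) with $1/|k|$ replaced by $|N|$, for any field $N$ that is smooth in the coordinates $(t,y)$ and has $ds(N)=1$. Indeed, such fields approximate $\nabla s/|\nabla s|^2$ uniformly on compact sets.

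Consider the $C^1$ fields
$$X^\lambda=X+\lambda^{-1}\cos(\lambda s)\,V .$$
We have $\|X^\lambda-X\|_{C^1}\le\sup|V||k|+O(1/\lambda)<\varepsilon$ for large $\lambda$. Let $\psi_\lambda$ be an integral given by (5), normalized to have mean zero. On $Q$,
$$\partial_t\psi_\lambda+\lambda^{-1}\cos(\lambda s)\,d\psi_\lambda(V)=0 .$$
Multiply by $\lambda\theta\cos(\lambda s)$ and integrate by parts in $t$. Then use $\lambda\cos(\lambda s)=N(\sin\lambda s)$ and integrate by parts again:
$$\int\theta\cos^2(\lambda s)\,d\psi_\lambda(V)=\int\psi_\lambda\,\partial_t\theta\,\lambda\cos(\lambda s)=-\int\sin(\lambda s)\Big[\partial_t\theta\,d\psi_\lambda(N)+\psi_\lambda\operatorname{div}(\partial_t\theta\,N)\Big].$$

By Rellich's theorem, the $\psi_\lambda$ form a precompact set in $L^1$. The Riemann–Lebesgue lemma is uniform on such sets, so the term containing the divergence tends to $0$ as $\lambda\to\infty$.

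In the two terms containing $d\psi_\lambda$, replace $d\psi_\lambda$ by $d\varphi$. By Hölder's inequality for the measure $J\,dt\,dy$, the total error is at most
$$\eta\Big(\int(\theta|V|+|\partial_t\theta||N|)^qJ^{1-q}\Big)^{1/q}.$$
After this replacement, the Riemann–Lebesgue lemma shows that the two terms tend to $\frac12\int\theta\,d\varphi(V)$ and to $0$. This proves (7).

By (6) and (7), $S/4\le\eta(CS)^{1/q}$. Hence $S\le(4\eta)^dC^n$. ∎

### 5.3 Construction of probes

**Lemma 6.** *There are $c,C>0$ such that, for every $\varepsilon>0$, there exist $F_l$, $I_l$, $m$ and $\varepsilon$-probes as in Lemma 5, with $\int_Fm\ge c$.*

Lemmas 4–6 give $c\le4(4\eta)^dC^n$ for every $\eta>0$. This contradiction proves the first part of Theorem B.

*Proof of Lemma 6.* Fix $0\le b\in C_c^\infty(0,\delta)$ with $\int b=1$. For $y\in K$, let $e(t,y)$ be the vector with $\xi(y)(e)=1$ and $|e|=1/|\xi(y)|$. Put
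$$C_0=\max_{y\in K}\int_0^\delta\big(b/|\xi(y)|\big)^qJ^{1-q}\,dt,\qquad C=8^qC_0+1 .$$
We distinguish two cases, which do not depend on $\varepsilon$.

**Case 1: some Borel subset of $K$ of positive measure meets every orbit at most once.**

Replace $K$ by a compact subset of that set with positive measure. Then $\iota$ is injective on $\mathbb R\times K$. In particular, $\int_{\mathbb R}J\,dt<\infty$ for almost every $y\in K$.

We first show that for almost every $y\in K$ there is $k$ with
$$\int_0^\infty|k|^dJ\,dt=\int_{-\infty}^0|k|^dJ\,dt=\infty.\tag{8}$$

Let $w=\max_i|dy_i|$. Contracting the volume form with $X=\partial_t$ gives $|X|=J\,|dy_1\wedge\dots\wedge dy_n|\le Jw^n$. By Hölder's inequality, the length $\Lambda(T,y)=\int_T^\infty|X|\,dt$ satisfies
$$\Lambda(T,y)^d\le\Big(\int_T^\infty w^dJ\,dt\Big)^n\int_T^\infty J\,dt.\tag{9}$$

Let $K'$ be the set of $y\in K$ for which both integrals on the right are finite at $T=0$. The forward orbit of such a point has finite length, so it converges to a zero of $X$. Let $T_\rho(y)$ be the least $T\ge0$ with $\Lambda(T,y)\le\rho$. As $\rho\to0$ we have $T_\rho(y)\to\infty$, and eventually $\Lambda(T_\rho(y),y)=\rho$. So (9) gives
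$$\rho^{-d}\int_{T_\rho(y)}^\infty J\,dt\longrightarrow\infty\qquad(y\in K').$$
On the other hand, these orbit tails are disjoint and lie within distance $\rho$ of the finite set $\operatorname{Sing}X$. Their total volume is therefore $O(\rho^d)$. Fatou's lemma gives $|K'|=0$.

Thus, for almost every $y$, the covectors $k$ with $\int_0^\infty|k|^dJ\,dt<\infty$ form a proper linear subspace. The same holds in negative time. Any $k$ outside these two subspaces satisfies (8).

Given such $y$ and $k$, take $V=\Theta^{-1}be$, with the constant $\Theta$ so large that $|V||k|<\varepsilon$. Set $\theta=\Theta$ on $[0,\delta]$. The gain is $1$, and the cost on $[0,\delta]$ is at most $C_0$. On $[\delta,T]$, let $\theta$ decrease to $0$ with
$$\theta'=-\Theta|k|^dJ/A_T,\qquad A_T=\int_\delta^T|k|^dJ\,dt .$$
Since $nq=d$, this part costs $\Theta^qA_T^{1-q}$, which tends to $0$ as $T\to\infty$ by (8). Do the same in negative time. Then approximate $\theta'$ in $L^q$ on each of the two transition intervals by a smooth compactly supported function with the same sign and integral. This yields an $\varepsilon$-probe of gain $1$ and cost $<C$.

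The set of $y\in K$ having an $\varepsilon$-probe on $[-T,T]$ with gain $>1/2$ and cost $<C$ is relatively open in $K$. As $T\to\infty$, it increases to a set of full measure in $K$. For large $T$, take a compact subset $F_1$ of it with $|F_1|\ge|K|/2$. The lemma holds with $I_1=[-T,T]$, $m=1$ and $c=|K|/2$.

**Case 2: every Borel subset of $K$ meeting each orbit at most once is null.**

Successive visits of an orbit to $\Sigma$ are more than $\delta$ apart. They are related by countably many local $C^1$ holonomy diffeomorphisms of $\Sigma$, which preserve null sets. By hypothesis, the first visits and the last visits to any Borel subset of $K$ form a null set. So, after discarding an invariant null set, the first return map $R:K\to K$ is an aperiodic, nonsingular, conservative Borel bijection.

Let $t_j(y)$ be the time of the $j$-th return, and let $m_j(y)$ be the absolute Jacobian of the corresponding holonomy, with $t_0=0$ and $m_0=1$. Holonomies preserve $u$ almost everywhere. The chain rule therefore gives, for almost every $y$,
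$$J(t_j+t,y)=m_j(y)\,J(t,R^jy),\qquad|\xi(y)|_{(t_j+t,y)}=|\xi(R^jy)|_{(t,R^jy)}.\tag{10}$$

We use two standard facts.

* *Hopf's criterion* [A, §1.3]: conservativity implies $\sum_{j\ge0}m_j=\infty$ almost everywhere.
* *The marker lemma* [KM, Lemma 6.7]: an aperiodic Borel bijection admits a decreasing sequence of Borel sets, each meeting every orbit, with empty intersection.

Put $a=\varepsilon/(2\max b)$. Choose an integer $\ell$, and then a Borel set $A\subset K$ meeting every $R$-orbit, such that
$$Z=\Big\{y\in K:\sum_{j=0}^{\ell}m_j(y)<1/a\Big\}\cup\bigcup_{j=1}^{\ell}R^{-j}A$$
has measure less than $a|K|/4$.

For almost every $y\in A$, let $h(y)$ be its first return time to $A$ under $R$, and put $m(y)=\sum_{j<h(y)}m_j(y)$. The blocks $\{R^jy:0\le j<h(y)\}$ partition $K$ up to a null set. Hence $\int_Am=|K|$.

Call $y\in A$ *good* if $m_j(y)\le a\,m(y)$ for all $0\le j<h(y)$. If $j<h(y)$ and $R^jy\notin Z$, then $j+\ell<h(y)$, and so
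$$m(y)\ge m_j(y)\sum_{i=0}^{\ell}m_i(R^jy)\ge m_j(y)/a .$$
Thus a point that is not good satisfies $a\,m(y)\le\sum_{j<h(y)}m_j(y)1_Z(R^jy)$. Integrating shows that such points contribute at most $|Z|/a<|K|/4$ to $\int_Am$.

For a good point $y$ satisfying (10), put
$$\gamma(t)=\sum_{j<h}\frac{m_j}{m}\,b(t-t_j),\qquad\Gamma(t)=\int_{-\infty}^t\gamma ,$$
$$k=\xi(y),\qquad\theta=6m\,\Gamma(1-\Gamma),\qquad V=\gamma e .$$
The summands of $\gamma$ have disjoint supports, so $|V||k|=\gamma\le a\max b<\varepsilon$. The gain is $6m\int\Gamma(1-\Gamma)\Gamma'=m$. Moreover,
$$\theta|V|+|\theta'|/|k|\le8m\gamma/|k| .$$
By (10), the cost is at most
$$8^qC_0\sum_{j<h}m_j^q\,m_j^{1-q}=8^qC_0\,m<Cm .$$

This is an $\varepsilon$-probe on $[0,T(y)]$, where $T(y)$ is the first rational, in a fixed enumeration, that lies in $(t_{h-1}+\delta,t_h)$. The orbit arcs $\iota([0,T(y)]\times\{y\})$ are embedded and pairwise disjoint, because each ends before the next visit to $A$.

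By inner regularity, there are finitely many disjoint compact sets $F_l$ of such good points, with $T$ constant on each, such that $\int_{\bigcup F_l}m\ge|K|/2$. The lemma holds with $c=|K|/2$. ∎

### 5.4 Sharpness

Let $1\le p<d$, and choose $\kappa>0$ with $p(1+\kappa)<d(1-\kappa)$. Take a gradient field of a Morse function, for a metric in which the linear part is $\mathrm{Id}$ at each source and $-\mathrm{Id}$ at each sink. Almost every orbit runs from a source to a sink. Such a connection persists for every $C^1$-close field $X$.

For such an $X$, take a small transversal $\Sigma$ to the connection. Then $\iota$ is injective on $\mathbb R\times\Sigma$, and the orbits of $\Sigma$ converge uniformly to the source in negative time and to the sink in positive time. Choose $0\ne u\in C_c^\infty(\Sigma)$. Define $\varphi(X_t(y))=u(y)$ on the tube and $\varphi=0$ elsewhere. This is a bounded nonconstant first integral, of class $C^1$ outside two points.

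If $X$ is close enough to the gradient field, then on $\mathbb R\times\operatorname{supp}u$ we have
$$|d\varphi|\le\mathrm{const}\cdot e^{(1+\kappa)|t|},\qquad J\le\mathrm{const}\cdot e^{-d(1-\kappa)|t|}.$$
Hence $\int|d\varphi|^p<\infty$. Since $d\ge2$ and $\varphi$ is bounded, the two points are removable, and $\varphi\in W^{1,p}(M)$. This completes the proof of Theorem B. ∎
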